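\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,esint,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\title[Sharp H\"older estimates for the porous medium equation]{Sharp H\"older estimates for solutions of the porous medium equation with external forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the best H\"older exponent for $\partial_tu-\Delta u^m=\Div f+g$. In dimension $n\ge2$ this exponent has been unknown even for $f=g=0$. We determine it for all $m\ge m_0(n)$: it is the exponent $\gamma_G$ of the focusing solution of Aronson and Graveleau. Moreover, $u^{1/\gamma_G}$ is Lipschitz continuous in space for every bounded solution of the Cauchy problem without forces. For every $m>1$ we obtain scale invariant H\"older estimates with forces in weak Lebesgue spaces. They hold up to the smaller of the best homogeneous exponent and an explicit exponent given by the forces, and both restrictions are sharp.
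\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with nonnegative solutions of
\begin{equation}\label{eq}
\partial_tu-\Delta u^m=\Div f+g,\qquad m>1,\quad x\in\R^n .
\end{equation}
The equation is called \emph{homogeneous} if $f=g=0$. We use the cylinders
\[
Q_{R,M}=(t_0-R^2M^{1-m},t_0]\times B_R(x_0),\qquad Q_R=(-R^2,0]\times B_R .
\]

\begin{definition}
A \emph{solution} is a locally bounded function $u\ge0$ with $\nabla u^m\in L^2_{\rm loc}$ which satisfies \eqref{eq} in the sense of distributions. The \emph{best homogeneous exponent} $\gamma_*=\gamma_*(n,m)$ is the supremum of those $\gamma\in(0,1)$ for which there is a constant $C$ with
\[
|u(0,x)-u(0,y)|\le C|x-y|^\gamma\qquad(x,y\in B_{1/2})
\]
for all homogeneous solutions $0\le u\le1$ in $Q_1$.
\end{definition}

Caffarelli--Friedman \cite{CF} and DiBenedetto--Friedman \cite{DF} proved H\"older continuity, so $\gamma_*>0$. Plane waves show that $\gamma_*\le\min\{1,\frac1{m-1}\}$, and equality holds for $n=1$ \cite{AC86}. For $n\ge2$, Aronson--Graveleau \cite{AG} constructed a radial self-similar solution in which a hole closes at $t=0$, with
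\[
u(0,x)=c|x|^{\gamma_G},\qquad 0<\gamma_G=\gamma_G(n,m)<\tfrac1{m-1}.
\]
Hence $\gamma_*\le\gamma_G$. The number $\gamma_G$ is the solution of a nonlinear eigenvalue problem. Angenent--Aronson showed that this solution describes radial hole filling \cite{AA95}, and also that non-radial self-similar solutions bifurcate from it \cite{AA01}. Thus it is not clear that the radial singularity is the worst one. Lipschitz bounds are known for $u^m$ when $(n-1)(m-1)^2<1$ (B\'enilan, see the account in \cite{GS}), and for $u^{m-1}$ after a waiting time or under a cone condition \cite{CVW,GS,LWZ}. To our knowledge, $\gamma_*$ has not been identified for any $m$ with $\gamma_G<1$ and $n\ge2$.

For the equation with forces, Mizuno \cite{M} obtained scale invariant estimates with a small unspecified exponent. His assumptions, which we keep, are
\[
f\in L^q(L^p_{\rm w}),\quad g\in L^{q/2}(L^{p/2}_{\rm w}),\quad p,q>2,\quad \sigma_0:=1-\tfrac2q-\tfrac np>0,
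\]
where $\|f\|_{L^p_{\rm w}}=\sup_K|K|^{\frac1p-1}\int_K|f|$. We write $\|f\|$ and $\|g\|$ for these two norms, and put
\[
\gamma_1=\frac{\sigma_0}{m-(m-1)/q},\qquad \gamma_2=\frac{2\sigma_0}{m-2(m-1)/q}.
\]
For $f=0$ and $g$ in a Lebesgue space, Ara\'ujo--Maia--Urbano \cite{AMU} reached all exponents $\gamma\le\gamma_2$ with $\gamma<\gamma_*/m$. Diehl \cite{D} replaced $\gamma_*/m$ by $2\gamma_*/(2+(m-1)\gamma_*)$. Our first theorem removes this loss and includes $\Div f$.

\begin{theorem}\label{thm1}
Let $m>1$, $n\ge1$ and $0<\gamma<\gamma_*$. Assume that
\begin{equation}\label{range}
\gamma\le\gamma_1\ \text{ unless } f=0,\qquad \gamma\le\gamma_2\ \text{ unless } g=0 .
\end{equation}
Let $u$ be a solution of \eqref{eq} in $Q_{R,M}$ with
\[
u\le M,\qquad R^{\sigma_0}\|f\|\le M^{m-\frac{m-1}q},\qquad R^{2\sigma_0}\|g\|\le M^{m-\frac{2(m-1)}q}.
\]
Then there is $C=C(n,m,p,q,\gamma)$ such that, in $Q_{R/2,M}$,
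\begin{equation}\label{est}
|u(t,x)-u(s,y)|\le CM\biggl(\frac{|x-y|+M^{\frac{m-1}2}|t-s|^{\frac12}}R\biggr)^\gamma .
\end{equation}
\end{theorem}

For a bounded solution of the Cauchy problem we may take $R=1$ and $M$ large. This gives a uniform estimate on $(\tau,\infty)\times\R^n$ for every $\tau>0$. The exponents $\gamma_1,\gamma_2$ cannot be increased (Remark \ref{rem}). Our main theorem identifies $\gamma_*$.

\begin{theorem}\label{thm2}
For every $n\ge2$ there is $m_0(n)$ such that the following statements hold for all $m\ge m_0(n)$.
\begin{enumerate}[\rm(i)]
\item Every bounded homogeneous solution in $(0,\infty)\times\R^n$ satisfies
\[
\bigl\|\nabla u^{1/\gamma_G}(t)\bigr\|_{\infty}\le C(n,m)\,\|u\|_\infty^{1/\gamma_G}\bigl(\|u\|_\infty^{m-1}t\bigr)^{-1/2}.
\]
In particular $u(t)\in C^{\gamma_G}(\R^n)$.
\item A homogeneous solution in $(-\infty,0]\times\R^n$ with $u(0,x)=o(|x|^{\gamma_G})$ as $|x|\to\infty$ is constant.
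\item $\gamma_*=\gamma_G$.
\end{enumerate}
\end{theorem}

No symmetry is assumed. The exponent is optimal in (i) by \cite{AA95}, and in (ii) by \cite{AG}. For $m\ge m_0(n)$ the best exponent for \eqref{eq} is therefore $\min\{\gamma_G,\gamma_1\}$, and it is $\min\{\gamma_G,\gamma_2\}$ if $f=0$. It is known that $m\gamma_G\to0$ as $m\to\infty$ \cite{AGV}. Our computations give
\begin{equation}\label{asy}
\gamma_G\sim\frac2{m\log m}\quad(n=2),\qquad
\gamma_G\sim|\mathbb S^{n-1}|\Bigl(\frac{n-2}{2\pi m}\Bigr)^{n/2}\quad(n\ge3).
\end{equation}
One would like to have $\gamma_*=\min\{1,\gamma_G\}$ for all $m>1$. We do not prove this: the range $m<m_0(n)$ remains open, and our $m_0(n)$ is not explicit. We also leave open the endpoint $\gamma=\gamma_*$ in Theorem \ref{thm1}.

The strategy for Theorem \ref{thm2} is as follows. We measure the amplitude of a solution relative to the focusing solution by testing with an explicit solution of the adjoint linearized equation. By the convexity of $u^m$, a deviation from the focusing solution near the hole lowers the amplitude, while a deviation far from the hole may raise it. For large $m$ the far region is governed by the heat equation, and a Liouville argument shows that the first effect dominates. Holes in the far region are handled by a truncation, like the latent heat in the Stefan problem. The linearization at the focusing solution was studied in \cite{AA01}, and fixing a parameter by an orthogonality condition is the usual modulation technique. Theorem \ref{thm1} is proved by a blow-up argument in the manner of Simon \cite{S}.

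In Section 2 we state a growth lemma and deduce both theorems. Section 3 constructs the test function, and Section 4 proves the growth lemma. The appendix treats the focusing profile for large $m$.

We write $A\asymp B$ if $A/B$ lies between two positive constants, $\fint$ for a mean value, and $h_\pm=\max\{\pm h,0\}$.

\section{Growth lemma and proof of the main theorems}
We use two known results.
\begin{enumerate}[(A)]
\item Solutions in $Q_2$ have a H\"older modulus in $Q_1$ which depends only on $n,m,p,q$ and on bounds for $u$, $\|f\|$, $\|g\|$ (\cite{DF}, \cite[Section 2]{M}). By the energy inequality, locally uniform limits of solutions whose forces tend to zero are homogeneous solutions.
\item A homogeneous solution in $(t_0,t_1]\times\R^n$ satisfies $\Delta u^{m-1}\ge-C/(t-t_0)$ and $\partial_tu\ge-Cu/(t-t_0)$, where $C=C(n,m)$ \cite{AB}. No growth condition is needed, by \cite{AC83,BCP,DK}. In particular, solutions in $(-\infty,0]\times\R^n$ are nondecreasing in time.
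\end{enumerate}
For $n\ge2$ we put
\[
\kappa=m\gamma_G,\qquad k=(m-1)\gamma_G,\qquad\alpha=\frac1{2-k},\qquad\beta=\frac1{m-1}.
\]
Setting $v=u^m$ and multiplying time by $m$, we write the homogeneous equation as
\begin{equation}\label{veq}
\partial_tb(v)=\Delta v,\qquad b(v):=mv^{1/m}.
\end{equation}
It is invariant under $v\mapsto\Lambda^{-1}v(r^2\Lambda^{\frac1m-1}t,rx)$. Let $S(R)=\max_{|x|\le R}v(0,x)$.

\begin{lemma}[growth lemma]\label{growth}
Let $n\ge2$ and $m\ge m_0(n)$. There is $\delta=\delta(n,m)\in(0,1)$ with the following property. Let $v$ be a continuous solution of \eqref{veq} in $[-T,0]\times\R^n$ such that $e^{\delta t/T}v$ is nondecreasing in $t$, and
\[
v(0,0)\le\delta,\qquad S(1)=1,\qquad S(R)\le R^\kappa\quad(R\ge1).
\]
Then $S(R)\ge\frac12R^\kappa$ for $1\le R\le\delta T^\alpha$.
\end{lemma}

We admit this lemma for the rest of the section.

\begin{proof}[Proof of Theorem \ref{thm2} {\rm(i), (ii)}]
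Suppose that $e^{\delta t/T_0}v$ is nondecreasing on $[-T_0,0]$, that $S(r)=o(r^\kappa)$ as $r\to\infty$, and that $r_0>0$ satisfies $S(r_0)>0$ and $\delta S(r_0)\ge v(0,0)$. Let $K=\max_{r\ge r_0}S(r)r^{-\kappa}$ be attained at $r_*$. We rescale with $r=r_*$ and $\Lambda=S(r_*)$. Lemma \ref{growth} then gives
\begin{equation}\label{g2}
S(r)\ge\tfrac12Kr^\kappa\qquad\text{for } r_*\le r\le\bar r:=\delta\bigl(T_0K^{1-\frac1m}\bigr)^\alpha .
\end{equation}

In case (ii), $T_0$ is arbitrary by (B). If $S$ were unbounded, then $r_0$ would exist and \eqref{g2} would contradict $S(r)=o(r^\kappa)$. So $S$ is bounded, and $v$ is bounded by monotonicity. By (A) and scaling, $v$ is constant.

In case (i), we normalize $\|u\|_\infty=1$ and $t=1$, and put $v(t,x)=u^m(1+t/m,x_0+x)$. By (B) we may take $T_0=T_0(n,m)$. Suppose that $h=v(0,0)>0$, and let $r_0$ be the first radius with $S(r_0)=h/\delta$, if there is one. Since $S\le1$, we have $K\bar r^\kappa\le2$: use \eqref{g2} if $\bar r\ge r_*$, and $Kr_*^\kappa\le1$ otherwise. Thus $K\le C$, and in all cases
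\[
S(r)\le\max\{h/\delta,\ Cr^\kappa\}\qquad(r>0).
\]
We rescale with $\Lambda=h$ and $r=ch^{1/\kappa}$, where $c^2=T_0$. The result is bounded by $C$ in $Q_1$ and equals $1$ at the origin. By (A) it exceeds $\frac12$ in a fixed smaller cylinder, where the classical gradient estimates apply. Hence $|\nabla v(0,0)|\le Ch^{1-1/\kappa}$. So the continuous function $v^{1/\kappa}=u^{1/\gamma_G}$ has bounded gradient where it is positive, and (i) follows.
\end{proof}

\begin{lemma}\label{blow}
Let $0<\gamma<\min\{1,\frac1{m-1}\}$ satisfy \eqref{range}. Assume that $u(0,\cdot)$ is constant for every homogeneous solution in $(-\infty,0]\times\R^n$ with $u(0,x)\le C(1+|x|)^\gamma$. Then the conclusion of Theorem \ref{thm1} holds.
\end{lemma}

\begin{proof}
By scaling we may assume that the cylinder is $Q_1$ and that $u,\|f\|,\|g\|\le1$. Let $d=d(t,x)=\min\{1-|x|,\sqrt{1+t}\}$. For $0<\nu<\frac14$ put
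\[
K=\sup_{|x-y|\le d/2}\frac{|u(t,x)-u(t,y)|}{\max\{|x-y|/d,\nu\}^\gamma}<\infty .
\]
We claim that $K$ is bounded independently of $u,f,g,\nu$. Suppose that $K\to\infty$ along a sequence. We choose an almost maximizing pair and rescale parabolically by its value of $d$. This does not increase the norms of the forces. We obtain solutions in $Q_1$ and points $y_0$ such that, with $r=\max\{|y_0|,\nu\}$ and $\omega=Kr^\gamma$,
\[
|u(t,x)-u(t,y)|\le2K\max\{|x-y|,\nu\}^\gamma\ \text{ in }Q_{1/8},\qquad|u(0,y_0)-u(0,0)|\ge\tfrac\omega2 .
\]
Since $\omega\le2$, we have $r\to0$. Put $h=u(0,0)+\omega$ and $\tau=r^2h^{1-m}\le r^2\omega^{1-m}\to0$. The function $z(t,x)=(u(\tau t,rx)-u(0,0))/\omega$ is defined on cylinders which exhaust $(-\infty,0]\times\R^n$. It satisfies
\begin{gather*}
\partial_tz-\Div(\mathsf A\nabla z)=\Div\tilde f+\tilde g,\qquad \mathsf A=m(u/h)^{m-1}\le m(1+|z|)^{m-1},\\
|z(t,x)-z(t,y)|\le2\max\{|x-y|,1\}^\gamma,\qquad z(0,0)=0,\qquad|z(0,y_0/r)|\ge\tfrac12 .
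\end{gather*}
By \eqref{range} and $h\ge\omega$,
\[
\|\tilde f\|\le r^{\sigma_0}\omega^{-m+\frac{m-1}q}\|f\|\to0,\qquad
\|\tilde g\|\le r^{2\sigma_0}\omega^{-m+\frac{2(m-1)}q}\|g\|\to0 .
\]

Fix $R\ge1$. Let $\zeta_R$ be a standard mollifier supported in $B_R$, and $\bar z(t)=\int z\zeta_R\,dx$. Then $|\bar z(0)|\le2R^\gamma$. As long as $|\bar z|\le4R^\gamma$, the equation gives $|\bar z'|\le CR^{m\gamma-2}$, up to force terms whose time integrals tend to zero. Hence eventually $|z|\le CR^\gamma$ on $(-cR^{2-(m-1)\gamma},0]\times B_R$. Thus $z$ is locally bounded.

Pass to a subsequence such that $\omega/h$ converges. If the limit is positive, then by (A) a subsequence of $u(\tau t,rx)/h$ converges locally uniformly. Its limit is a homogeneous solution of growth $\gamma$ which is not constant at $t=0$, contrary to the assumption. If $\omega/h\to0$, then $\mathsf A\to m$ locally uniformly. By the linear H\"older estimate \cite[Chapter III]{LSU}, a subsequence of $z$ converges locally uniformly to a solution of $\partial_tz=m\Delta z$. The differences $z(t,x+y)-z(t,x)$ are bounded ancient solutions, so they are constant. Then $z(0,\cdot)$ is affine and sublinear, hence constant, which is again a contradiction.

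Letting $\nu\to0$, we obtain the spatial estimate in $Q_{3/4}$. For the time estimate we test with $\zeta_r(\cdot-x)$, where $r=|t-s|^{1/2}$ is small. This gives
\[
|u(t,x)-u(s,x)|\le C\bigl(r^\gamma+r^{\sigma_0}\|f\|+r^{2\sigma_0}\|g\|\bigr)\le Cr^\gamma ,
\]
because $\gamma_1\le\sigma_0$ and $\gamma_2\le2\sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Theorem \ref{thm2} {\rm(iii)}]
Let $\gamma<\gamma'<\gamma_*$, and let $u$ be an ancient homogeneous solution with $u(0,x)\le C(1+|x|)^\gamma$. By (B), $u\le CR^\gamma$ in $(-\infty,0]\times B_R$ for $R\ge1$. The definition of $\gamma_*$ and scaling give
\[
|u(0,x)-u(0,y)|\le CR^{\gamma-\gamma'}|x-y|^{\gamma'}\to0\qquad(R\to\infty).
\]
So Lemma \ref{blow} yields Theorem \ref{thm1}. For $m\ge m_0(n)$, Theorem \ref{thm2} (ii) and Lemma \ref{blow} with $f=g=0$ give $\gamma_*\ge\gamma_G$. The focusing solution gives the opposite inequality.
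\end{proof}

\begin{remark}\label{rem}
We show that $\gamma_1$ and $\gamma_2$ are sharp. Let $\psi=\exp(-1/(1-t^2-|x|^2))$ in the unit ball of $\R^{1+n}$, and $\psi=0$ outside. For $i\in\{1,2\}$ put $r_j=2^{-j}$, $\omega_j=j^{-2}r_j^{\gamma_i}$, $\tau_j=r_j^2\omega_j^{1-m}\to0$, and
\[
u=\sum_{j\ge j_0}\omega_j\,\psi\Bigl(\frac{t-1}{\tau_j},\frac{x-4r_je_1}{r_j}\Bigr).
\]
The supports of the terms are disjoint. For $i=1$ take $f=-\nabla u^m$ and $g=\partial_tu$. For $i=2$ take $f=0$ and $g=\partial_tu-\Delta u^m$. The $j$-th term contributes at most $Cj^{-2}$ to $\|f\|+\|g\|$. However, $u(1,\cdot)\notin C^\gamma$ for any $\gamma>\gamma_i$.
\end{remark}

\section{The test function and the balance law}
From now on $n\ge2$ and $m$ is large. Constants depend only on $n$ unless indicated by a subscript, and $o(1)$ refers to $m\to\infty$.

We state the result of \cite{AG} precisely. For every $\xi_0>0$ there is a solution $V$ of \eqref{veq} in $t\le0$ of the form
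\[
V(t,x)^{1-\frac1m}=|t|^{\alpha k}a(\xi),\qquad\xi=|x|/|t|^\alpha .
\]
Here $a=0$ on $[0,\xi_0]$, $a>0$ on $(\xi_0,\infty)$, $a\in C^1[\xi_0,\infty)$, $\beta a'(\xi_0)=\alpha\xi_0$, and $a/\xi^k$ has a finite positive limit at infinity. These profiles are related by $a\mapsto\mu^{-2}a(\mu\,\cdot)$. With $\Delta$ the radial Laplacian, the equation reads
\begin{equation}\label{ode}
\Delta a=a'D/a-\alpha k,\qquad D:=\alpha\xi-\beta a'\qquad(\xi>\xi_0).
\end{equation}
Put $\eps=(m-1)\alpha\xi_0^n$ and $\Gamma(\xi)=\int_{\xi_0}^\xi s^{1-n}ds$. The next lemma is proved in the appendix.

\begin{lemma}\label{prof}
The profile can be normalized so that $a(1)=1$ and the following hold.
\begin{enumerate}[\rm(i)]
\item $\xi_0\to0$, $\eps\Gamma(1)\to1$ and $\kappa\le C\eps$. In particular $\alpha\to\frac12$, $\eps\xi_0^{2-n}\le C$, and $\eps\asymp m^{1-n/2}$ for $n\ge3$, while $\eps\asymp1/\log m$ for $n=2$.
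\item On $(\xi_0,2]$ we have $a'\asymp\eps\xi^{1-n}$, $a\asymp\eps\Gamma$ and $0\le D/a\le C$.
\item For $\xi\ge1$ we have $\xi^k\le a\le(1+C\eps)\xi^k$ and $0\le\xi a'\le C\eps a$.
\item On $(\xi_0,\infty)$ the function $2a-\xi a'$ changes sign exactly once, at a point $\xi_1\le C\xi_0$, and $a(\xi_1)\ge c\eps$.
\end{enumerate}
\end{lemma}

In particular, for every $r>0$,
\begin{equation}\label{Vout}
V=(1+O_r(\eps))|x|^\kappa,\qquad|x||\nabla V|\le C_r\eps V\qquad\text{where }\xi\ge r .
\end{equation}
We define $\rho(\xi)=\exp(-\int_{\xi_0}^\xi D/a)$ and
\[
\varphi(\xi)=\begin{cases}\rho\,(a-\frac12\xi a'),&\xi\ge\xi_0,\\ \frac\eps2\bigl((n+\gamma_G)\Gamma-\xi_0^{2-n}\bigr),&0<\xi<\xi_0,\end{cases}
\qquad\phi(t,x)=|t|^{-\alpha(n+\gamma_G)}\varphi(\xi).
\]
Then $\partial_t\phi=|t|^{-\alpha(n+\gamma_G)-1}\chi(\xi)$, where $\chi=\alpha((n+\gamma_G)\varphi+\xi\varphi')$. For $\xi>\xi_0$, differentiation with \eqref{ode} and $\alpha(2-k)=1$ gives
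\[
2\varphi'=\rho\bigl((n+2\beta)a'-\xi\bigr),\qquad\chi=\rho\bigl(\alpha(n+\gamma_G)a-\tfrac12\xi D\bigr),\qquad\Delta\varphi=-\chi/a .
\]
For $\xi<\xi_0$ we find $\chi=\frac\alpha2(n+\gamma_G)(2+\gamma_G)\eps\Gamma<0$. The relation $\beta a'(\xi_0)=\alpha\xi_0$ shows that $\varphi$ is $C^1$ across $\xi_0$. Consequently
\begin{equation}\label{adj}
\Delta\phi=-V^{\frac1m-1}\partial_t\phi\,\one_{\{V>0\}}+c(t)\,\delta_{x=0},
\end{equation}
where $0<c(t)\le C\eps$ for $t$ in the interval $J:=[-1,-2^{-1/\alpha}]$.

By Lemma \ref{prof}, $D/a$ is bounded on $(\xi_0,2]$ and tends to $\xi/2$ locally uniformly in $(0,\infty)$. Also $D/a\ge\sqrt\xi/4$ for $\xi\ge1$. Hence $\chi/(\rho a)\to\frac n2-\frac{\xi^2}4\ge\frac7{16}$ uniformly on $(\xi_0,\frac32]$, and we obtain
\begin{equation}\label{w}
\begin{gathered}
\chi\asymp\eps\Gamma\ \ (0<\xi\le\tfrac32),\qquad
0<-\varphi\le C\eps(\xi_0^{2-n}+|\Gamma|)\ \ (\xi<\xi_1),\\
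0\le\varphi\le a,\qquad\varphi+|\chi|+\xi|\varphi'|\le Ce^{-\xi}\ \ (\xi\ge\xi_1),\\
\varphi\to e^{-\xi^2/4}\ \text{ locally uniformly in }(0,\infty).
\end{gathered}
\end{equation}
These bounds also give
\begin{equation}\label{neg}
m\int_{B_{\xi_1}}(|\varphi|+|x||\nabla\varphi|)\,dx\le Cm\xi_0^n\le C\eps .
\end{equation}

Let $\lambda(t)$ be $e^{-3}$ times the value of $V$ on the sphere $\xi=\xi_1$. It is a multiple of $|t|^{\alpha\kappa}$, and $\log(1/\lambda)\le C\log(1/\eps)$ on $J$. For a solution $v$ of polynomial growth we define
\begin{gather*}
\ell=(b(\lambda)-b(v))_+,\qquad Y=b(v)+\ell\one_{\{\phi>0\}}-b(V),\qquad\mathcal F[v](t)=\int Y\phi\,dx,\\
H=V^{1/m}(v/V-1)-Y\qquad\text{on }\{V>0\}.
\end{gather*}

\begin{lemma}\label{point}
On $\{V>0\}$ we have $H\ge0$, and $|Y|\le KH+CV^{1/m}/K$ for all $K\ge C$. For $t\in J$ and $\frac12\le v,V\le2$ we have $H\asymp(v-V)^2$. If $t\in J$, $\xi\ge\frac13$ and $y:=v/V-1\le1$, then
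\[
|Y|\le C\xi\bigl(|y|+\log\tfrac1\eps\,\one_{\{y<-1/2\}}\bigr),\qquad
H\le C\xi\bigl(y^2+\log\tfrac1\eps\,\one_{\{y<-1/2\}}\bigr).
\]
\end{lemma}

\begin{proof}
Put $z=Y/V^{1/m}$. If $\ell\one_{\{\phi>0\}}=0$, then $H/V^{1/m}=(1+z/m)^m-1-z$. This function of $z$ is convex, vanishes to second order at $0$, and has second derivative $\asymp1$ on $[-1,1]$. Otherwise $v<\lambda\le e^{-3}V$. Then $2\le-z\le\log(V/\lambda)$ and $|z|/2\le H/V^{1/m}\le|z|$. In both cases $H\ge cV^{1/m}\min\{z^2,|z|\}$. All assertions follow from these facts and \eqref{Vout}.
\end{proof}

\begin{lemma}[balance law]\label{bal}
Assume that $v/\lambda$ is nondecreasing in $t\in J$, and that $v\le2$ on $J\times B_1$. Then $\ell$ is nonincreasing in $t$. With all time integrals taken over $J$, put
\begin{align*}
e&=\iint_{\{V=0\}}b(v)|\partial_t\phi|+\iint_{\{V>0\}}H(\partial_t\phi)_++\int_{\R^n}\int\phi_+\,|d_t\ell|\,dx,\\
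l&=\iint_{\{V>0\}}H(\partial_t\phi)_-+\int c(t)v(t,0)\,dt .
\end{align*}
Then the increment of $\mathcal F[v]$ over $J$ equals $l-e$, and its oscillation on $J$ is at most $l+e$. Moreover, for $\xi_1\le r\le1$ and $K\ge C$,
\begin{equation}\label{inner}
\iint_{\{t\in J,\ \xi\le r\}}|Y\phi|\le CKe+C(\eps+r^n)/K .
\end{equation}
\end{lemma}

\begin{proof}
The function $\ell=b(\lambda)(1-(v/\lambda)^{1/m})_+$ is clearly nonincreasing. We test the equations for $v$ and $V$ with $\phi$. This is justified by mollifying and cutting off $\phi$, since $v$ and $V$ are continuous. By \eqref{adj},
\begin{multline*}
\frac d{dt}\int(b(v)-b(V))\phi=\int_{\{V=0\}}b(v)\partial_t\phi+c(t)v(t,0)\\
-\int_{\{V>0\}}\bigl(V^{\frac1m}(v/V-1)-b(v)+b(V)\bigr)\partial_t\phi .
\end{multline*}
Adding the Stieltjes product rule for $\int\ell\phi_+\,dx$, we obtain the assertions about $\mathcal F$.

We prove \eqref{inner}. For $\xi_1\le\xi\le r$ we have $0\le\phi\le C\partial_t\phi$, so Lemma \ref{point} gives the bound $CKe+Cr^n/K$. For $\xi<\xi_1$ put $s=\xi_0^{n-2}|\Gamma(\xi)|$ and $\mu=\eps\xi_0^{2-n}\le C$. By \eqref{w}, $|\phi|\le C\mu(1+s)$ and $|\partial_t\phi|\asymp\mu s$. We distinguish three regions.
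\begin{itemize}
\item The set $\{s<C/K\}$ has measure at most $C\xi_0^n/K$, and $|Y\phi|\le Cm$ on it. It contributes at most $C\eps/K$.
\item In the rest of $\{V=0\}$ we have $|Y\phi|\le CKb(v)|\partial_t\phi|$.
\item In the rest of $\{\xi_0<\xi<\xi_1\}$ we have $s\asymp\xi/\xi_0-1$ and $V^{1/m}\le Cs^\beta$. Lemma \ref{point} with $Ks$ in place of $K$ gives $|Y\phi|\le CKH\partial_t\phi+Cs^{\beta-1}/K$. Finally $\int s^{\beta-1}dx\le C\xi_0^n/\beta\le C\eps$.
\end{itemize}
Adding these bounds proves \eqref{inner}.
\end{proof}

\section{Proof of Lemma \ref{growth}}
We fix the parameters
\[
\eta=\eps^{1-\frac1{4n}},\qquad\bar d=\eps^{\frac12+\frac1{4n}},\qquad L=\lceil8\log_2\tfrac1\eps\rceil,\qquad\delta=4^{-L-2}\kappa .
\]
They satisfy
\begin{equation}\label{par}
\eps L=o(\eta),\qquad\eta=o(\bar d),\qquad\eta^{1+\frac1n}L=o(\bar d^2),\qquad\bar d^2=o(\eps).
\end{equation}
Suppose that the lemma fails for arbitrarily large $m$. Then there is a first radius $R_1\le\delta T^\alpha$ with $S(R_1)=(1-\eta)R_1^\kappa$. Define $N$ by $2^N\le R_1<2^{N+1}$. Since $S(R_1)\ge1$, we have $\log R_1\ge\eta/\kappa$, so $N>2L$. No upper bound for $N$ is available, and all estimates below are uniform in $N$ and $j$.

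For $0\le j\le N$ put $v_j(t,x)=2^{-j\kappa}v(2^{j/\alpha}t,2^jx)$. This scaling leaves $V$ and $\lambda$ unchanged, and $\mathcal F[v_{j-1}](-1)=\mathcal F[v_j](-2^{-1/\alpha})$. The function $v_j$ is defined on $[-T_j,0]$, where $T_j=2^{-j/\alpha}T\ge4^{L+2}$, and $e^{\delta t/T_j}v_j$ is nondecreasing. Since $\delta\le\alpha\kappa$, so is $v_j/\lambda$. Moreover,
\begin{equation}\label{env}
v_j\le e^\delta\max\{1,|x|\}^\kappa,\qquad v_j(t,0)\le2\delta2^{-\kappa j},\qquad\max_{|x|\le1}v_j(0,x)\ge1-\eta .
\end{equation}

\begin{lemma}\label{apriori}
For $0\le j\le N$, $1\le R\le2^L$ and $-R^2\le t\le0$,
\[
\fint_{B_R}|v_j(t,x)-1|^{1+\frac1n}dx\le C\eta^{1+\frac1n}.
\]
For $j=L$ we may replace $\eta$ by $\eps L$.
\end{lemma}

\begin{proof}
On $B_{4R}$ we have $v_j\le\Lambda:=1+C\eps L$. Put $\Lambda'=\Lambda^{1-1/m}$. The function $B(s)=b(s)-s/\Lambda'$ satisfies $0\le sB'(s)\le2$ on $(0,\Lambda]$, so $\partial_tB(v_j)\ge-2\delta/T_j$. Therefore
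\[
z=\Lambda-v_j+2\Lambda'\delta(1+t/T_j)\ge0,\qquad\partial_tz-\Lambda'\Delta z\ge0 .
\]
By \eqref{env}, $z\le C\eta$ at some point of $\{0\}\times\overline B_1$. The weak Harnack inequality \cite{T}, which holds for exponents below $1+\frac2n$, bounds the mean of $z^{1+1/n}$ over $(-3R^2,-2R^2)\times B_R$ by $C\eta^{1+1/n}$. The bound passes to each later time because $e^{\delta t/T_j}v_j$ is nondecreasing. For $j=L$, use $\max_{|x|\le1}v_L(0,x)\ge2^{-\kappa L}$ instead.
\end{proof}

Next we adjust the amplitude. The map
\[
(\mathcal T_\theta v)(t,x)=e^{-\theta}v\bigl(t,e^{\theta(1-\frac1m)/2}x\bigr)
\]
preserves \eqref{veq} and commutes with the scaling above. Put $F(v)=\mathcal F[v](-1)$, $V_\theta=\mathcal T_{-\theta}V$ and $I=\int_{\R^n}e^{-|x|^2/4}dx$.

\begin{lemma}\label{mod}
For $0\le j\le N$, the function $\theta\mapsto F(\mathcal T_\theta v_j)$ is Lipschitz on $|\theta|\le\sqrt\eta$, with derivative $-I+o(1)$. It has a zero $\theta_j=O(\eta)$, and
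\begin{equation}\label{rise}
\theta_L-\theta_{N-L}\ge c\eta .
\end{equation}
\end{lemma}

\begin{proof}
Write $\tilde b(s)=b(\max\{s,\lambda\})-m$, and evaluate all functions at $t=-1$. Then
\[
F(v)=\int\tilde b(v)\varphi_+-\int b(v)\varphi_-+c_m,\qquad c_m=\int b(V)\varphi_--\int(b(V)-m)\varphi_+ .
\]
For $\xi_1\le\xi\le1$ we have
\[
|b(V)-m|\varphi\le Ca|\log a|\le C(1-a)\le C\eps\int_\xi^1s^{1-n}ds .
\]
Together with \eqref{Vout}, \eqref{w} and \eqref{neg}, this gives $c_m=O(\eps)$ and $\int b(v_j)\varphi_-=O(\eps)$. Also
\begin{equation}\label{bt}
\tilde b(s)\le\max\{s,\lambda\}-1,\qquad|\tilde b(s)|\le C|s-1|+CL\one_{\{s<1/2\}} .
\end{equation}
We use Lemma \ref{apriori} on $B_{2^L}$ and \eqref{env} outside this ball, where $\varphi\le Ce^{-|x|}$ makes the contribution $O(\eps)$. We obtain $F(v_j)=O(\eta)$ and $F(v_L)=o(\eta)$. On $B_{2^L}$ we also have $v_{N-L}\le1-\eta+C\eps L$, because $2^N\le R_1<2^{N+1}$. Hence $F(v_{N-L})\le-c\eta$.

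To differentiate in $\theta$, change variables so that the dilation acts on $\varphi_\pm$. The term containing $\varphi_-$ contributes $O(\eps)$ by \eqref{neg}. Differentiating the dilation of $\varphi_+$ contributes at most $C\int|\tilde b(e^{-\theta}v_j)|e^{-|x|/2}dx=o(1)$. What remains is the integral of $-(e^{-\theta}v_j)^{1/m}\one_{\{e^{-\theta}v_j>\lambda\}}$ against the dilated $\varphi_+$, which tends to $-I$. Thus $\theta_j=(I^{-1}+o(1))F(v_j)$, and the lemma follows.
\end{proof}

For $1\le j\le N$, let $e_j,l_j\ge0$ be the quantities of Lemma \ref{bal} for $\mathcal T_{\theta_j}v_j$. That lemma gives $F(\mathcal T_{\theta_j}v_{j-1})=l_j-e_j$. By Lemma \ref{mod},
\begin{equation}\label{step}
\theta_{j-1}-\theta_j=(I^{-1}+o(1))(l_j-e_j).
\end{equation}
We shall contradict \eqref{rise} by showing that the $l_j$ are negligible in the sum. Let $\mathcal K=[-1,0]\times\{\frac12\le|x|\le1\}$ and
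\[
d_j=\min\Bigl\{\bar d,\ \max_{\mathcal K}|v_j-V_{\theta_j}|\Bigr\}\qquad(1\le j\le N).
\]
For $j>N$ put $d_j=1/\eps$, $e_j=0$ and $\theta_j=\theta_N$. Finally, for $j\ge1$, let
\[
E_j=e_j+d_j^2+|\theta_j-\theta_{j-1}|+\delta2^{-\kappa j},\qquad P_j=\sup_{i\ge1}2^{-|i-j|/2}E_i>0 .
\]

\begin{lemma}\label{tail}
For $1\le j\le N$,
\begin{equation}\label{loss}
l_j\le C\sum_{i\ge0}4^{-i}\bigl(d_{j+i}^2+|\theta_{j+i}-\theta_j|^2\bigr)+\delta2^{-\kappa j},\qquad|\theta_{j+i}-\theta_j|^2\le C\eta2^{i/2}P_j .
\end{equation}
In particular $l_j\le CP_j$. For $R\ge1$ and $t\in J$, the function $Y$ associated with $\mathcal T_{\theta_j}v_j$ satisfies $\int_{\{\xi\ge2R\}}|Y\phi|\,dx\le CR^{-1}\sqrt{P_j}$.
\end{lemma}

\begin{proof}
The second inequality in \eqref{loss} holds because $|\theta_{j+i}-\theta_j|$ is bounded by both $C\eta$ and $C2^{i/2}P_j$. Put $\omega_i=d_{j+i}+|\theta_{j+i}-\theta_j|$ and $y=v_j/V_{\theta_j}-1$. We claim that, for $t\in J$, the means over the annulus $2^{i-1}\le|x|\le2^i$ satisfy
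\[
\fint\bigl(|y|+L\one_{\{y<-1/2\}}\bigr)\le C\omega_i,\qquad\fint\bigl(y^2+L\one_{\{y<-1/2\}}\bigr)\le C\omega_i^2 .
\]
By \eqref{Vout} and \eqref{env} we have $|y|\le1$ there, which settles the case $j+i>N$. For $j+i\le N$, rescale the annulus into $\mathcal K$. If $d_{j+i}<\bar d$, then $|y|\le C\omega_i=o(1)$ pointwise. If $d_{j+i}=\bar d$, the claim follows from Lemma \ref{apriori} for $v_{j+i}$ and \eqref{par}.

By \eqref{w}, the set $\{V>0,\ \partial_t\phi<0\}$ lies in $\{\xi>\frac32\}$. For $t\in J$ this region is covered by the annuli with $i\ge0$, even after the dilation in $\mathcal T_{\theta_j}$. The assertions now follow from Lemma \ref{point}, the exponential decay in \eqref{w}, \eqref{env}, and $\omega_i^2\le C2^{i/2}P_j$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{key}
We have $d_j^2=o(P_j)$, uniformly for $L\le j\le N-L$.
\end{lemma}

\begin{proof}
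Otherwise there are $c_0>0$ and a sequence $m\to\infty$, with indices $j$ depending on $m$, such that $d_j^2\ge c_0P$, where $P=P_j$. Then $P\le\bar d^2/c_0=o(\eps)$. For each fixed $i\in\mathbb Z$ we eventually have $1\le j+i\le N$, and
\begin{equation}\label{small}
E_{j+i}+l_{j+i}\le C2^{|i|/2}P,\qquad|\theta_{j+i}-\theta_j|\le C_iP .
\end{equation}
Let $\Omega=(-\infty,0]\times(\R^n\setminus\{0\})$.

\emph{Step 1: $v_j\to1$ locally uniformly in $\Omega$.}
Fix $i$ and put $w=\mathcal T_{\theta_{j+i}}v_{j+i}$ and $\bar w=\fint_Jw\,dt$. Fix a ball $B=B_r(x_1)$, $r<1$, whose closure does not contain $0$. By \eqref{veq}, $|J|\Delta\bar w=f_1+f_2$, where $f_1$ is the increment of $\tilde b(w)$ over $J$ and $f_2$ is the decrease of $\ell$ over $J$.

By \eqref{bt} and Lemma \ref{apriori}, $|f_1|\le CL$ and $\int_B|f_1|\le C_B\eta$. So $f_1\to0$ in $L^n(B)$. Next, $0\le f_2\le m$. Since $\phi\ge c_B>0$ on $J\times B$, the last term in the definition of $e$ gives $\int_Bf_2\le C_Be_{j+i}=o(\eps)$.

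Let $\mathcal G$ be the Green function of $B$ with pole $x_1$. It belongs to $L^{n/(n-1)}$, so $\int\mathcal Gf_1\to0$. For $n\ge3$ we split the integral of $\mathcal Gf_2$ at the radius $sm^{-1/2}$, where $s>0$ is arbitrary. Since $\eps\asymp m^{1-n/2}$, we get
\[
\int\mathcal Gf_2\le Cs^2+s^{2-n}o(1).
\]
For $n=2$ we split at the radius $1/m$ and get $\int\mathcal Gf_2\le Cm^{-1}\log m+o(\eps)\log m$. In both cases $\int\mathcal Gf_2\to0$. Therefore
\[
\bar w(x_1)=\fint_{\partial B}\bar w+o(1).
\]
Averaging over the radius between $r/2$ and $r$ and using Lemma \ref{apriori}, we obtain $\bar w(x_1)\to1$, locally uniformly in $x_1\ne0$. Since $e^{\delta t/T_{j+i}}w$ is nondecreasing, $w\ge1-o(1)$ for $-2^{-1/\alpha}\le t\le0$, locally uniformly in $x\neq0$. As $i$ is arbitrary, this and \eqref{env} prove Step 1.

\emph{Step 2: the limit function.}
Both $v_j$ and $V_{\theta_j}$ solve $\partial_tv=v^{1-1/m}\Delta v$ and tend to $1$ locally uniformly in $\Omega$. By interior estimates \cite{LSU} the convergence holds with all derivatives. Thus
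\[
h_m=(v_j-V_{\theta_j})/\sqrt P
\]
solves a linear equation whose coefficients converge smoothly in $\Omega$ to those of the heat equation. The same is true with $j+i$ in place of $j$. By the interior $L^1$--$L^\infty$ estimate and Lemma \ref{apriori},
\[
\max_{\mathcal K}|v_{j+i}-V_{\theta_{j+i}}|\le C_i\eta<\bar d .
\]
So $d_{j+i}$ equals this maximum. By \eqref{small}, $|h_m|\le C2^{|i|/4}+o(1)$ on the copy of $\mathcal K$ at scale $2^i$. These sets cover the region $\{\xi\ge1\}$ of $\Omega$.

In the region $r\le\xi\le\frac32$, for fixed $r>0$ and large $m$, we have $\partial_t\phi\ge c$ on $J$, with $c$ independent of $r$. By Lemma \ref{point},
\[
\iint_{\{t\in J,\ r\le\xi\le3/2\}}(\mathcal T_{\theta_{j+i}}v_{j+i}-V)^2\le Ce_{j+i}\le C2^{|i|/2}P .
\]
Hence $h_m$ is bounded in $L^2_{\rm loc}(\Omega)$. A subsequence converges locally uniformly in $\Omega$ to a solution $h$ of the heat equation in $\Omega$. The two bounds show that $h\in L^2_{\rm loc}((-\infty,0)\times\R^n)$ and that
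\begin{equation}\label{hgrow}
\fint_{(t-R^2,t)\times B_R}h^2\le C_tR^{1/2}\qquad(t<0,\ R\ge1).
\end{equation}

\emph{Step 3: orthogonality.}
Let $\Phi=|t|^{-n/2}e^{-|x|^2/4|t|}$. We show that
\begin{equation}\label{orth}
\int h\Phi\,dx=0\qquad\text{for almost every }t<0 .
\end{equation}
By the choice of $\theta_{j+i}$, Lemma \ref{bal} and \eqref{small}, we have $\mathcal F[\mathcal T_{\theta_{j+i}}v_{j+i}]=O_i(P)$ on $J$. We divide by $\sqrt P$ and split the integral which defines $\mathcal F$ into three parts.
\begin{itemize}
\item On $\{r\le\xi\le R\}$ the integrand converges uniformly to $h(4^it,2^ix)\Phi(t,x)$.
\item The part $\{\xi\ge R\}$ is at most $C_i/R$, by Lemma \ref{tail}.
\item The part $\{\xi\le r\}$ has $L^1(J)$ norm at most $C_ir^{n/2}+o(1)$, by \eqref{inner} with $K=r^{n/2}/\sqrt P$.
\end{itemize}
Letting $m\to\infty$, and then $r\to0$ and $R\to\infty$, we obtain \eqref{orth} for $-4^i<t<-4^{i-1}$.

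\emph{Step 4: $h=0$.}
Let $\psi$ be smooth, compactly supported in $t<0$, and rapidly decreasing in $x$ together with its derivatives. If $\psi(t,0)=0$, then $\iint h(\partial_t+\Delta)\psi=0$. Indeed, cutting off $\psi$ in $|x|\le2r$ causes an error of at most
\[
\frac{C_\psi}r\iint_{\{|x|\le2r\}}|h|\le C_\psi r^{\frac n2-1}\|h\|_{L^2(\{|x|\le2r\})}\to0,
\]
where $t$ ranges over the support of $\psi$. For general $\psi$, apply this to $\psi-\vartheta(t)\Phi$ with $\vartheta=\psi(t,0)/\Phi(t,0)$. Since $(\partial_t+\Delta)(\vartheta\Phi)=\vartheta'\Phi$, \eqref{orth} gives the same conclusion.

Thus $h$ solves the heat equation in all of $(-\infty,0)\times\R^n$. By \eqref{hgrow} and the interior gradient estimate it is constant, and by \eqref{orth} it is zero. So $h_m\to0$ uniformly on $\mathcal K$, which contradicts $d_j^2\ge c_0P$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{growth}]
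Let $\sum'$ denote the finite sum over $L<j\le N-L$, and put $\mathcal E=\sum'E_j$. The first inequality in \eqref{loss} and \eqref{step} give the rough bound
\[
E_i\le C\eta+C4^{-(N-i)_+}\eps^{-2}\qquad(i\ge1).
\]
Since $2^{-L/2}\le\eps^4$, it follows that $\sum'P_j\le C(\mathcal E+\eta)$. Lemma \ref{key} yields $\sum'd_j^2\le o(1)(\mathcal E+\eta)$. Summing \eqref{loss}, we get
\[
{\sum}'l_j\le C{\sum}'d_j^2+C\bar d^2+C4^{-L}\eps^{-2}+C\eta{\sum}'P_j+C\delta/\kappa\le o(1)(\mathcal E+\eta).
\]
By \eqref{step},
\[
\mathcal E\le C{\sum}'(e_j+l_j+d_j^2)+C\delta/\kappa\le C{\sum}'e_j+o(1)(\mathcal E+\eta).
\]
Hence $\mathcal E\le C\sum'e_j+o(\eta)$, and so $\sum'l_j\le o(1)\sum'e_j+o(\eta)$. Using \eqref{step} once more, we conclude that
\[
\theta_L-\theta_{N-L}\le C{\sum}'l_j-c{\sum}'e_j\le o(\eta).
\]
This contradicts \eqref{rise} for large $m$.
\end{proof}

\appendix
\section{The focusing profile for large $m$}

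\begin{proof}[Proof of Lemma \ref{prof}]
By (B) applied to $V$, we have $\Delta a\ge0$ and $\xi a'\ge ka$. Thus $A=\xi^{n-1}a'$ is nondecreasing, $A(\xi_0)=\eps$, and $D\ge0$ by \eqref{ode}.

For the moment choose $\xi_0<\frac12$ so that $\eps\Gamma(1)=1$. This is possible for large $m$, and then $\xi_0\to0$ and $\eps\to0$. Since $A\ge\eps$ and $\Gamma$ is concave, on $(\xi_0,3]$ we have
\[
a\ge\eps\Gamma\ge\tfrac13(\xi-\xi_0),\qquad D\le\alpha\xi\bigl(1-(\xi_0/\xi)^n\bigr)\le n(\xi-\xi_0).
\]
So $A'/A\le D/a\le3n$, and $\eps\le A\le\eps e^{3n\xi}$. Since $\eps\Gamma\to1$ locally uniformly in $(0,3]$, it follows that $a\to1$ locally uniformly there. A rescaling $a\mapsto\mu^{-2}a(\mu\,\cdot)$ with $\mu\to1$ now achieves $a(1)=1$. This proves (ii) and $\eps\Gamma(1)\to1$. The latter gives the stated size of $\eps$.

Put $X=\xi a'/a$ and $Z=\xi^2/a$, and let a dot denote $\xi\,d/d\xi$. Then \eqref{ode} becomes the autonomous system
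\[
\dot X=\alpha Z(X-k)-(n-2)X-(1+\beta)X^2,\qquad\dot Z=Z(2-X).
\]
Our orbit satisfies $X\to\infty$ as $\xi\downarrow\xi_0$, $X\ge k$, and $\liminf_{\xi\to\infty}X=k<2$. Also $Z\to\infty$ at both ends. On the line $X=2$ we have $\dot X=Z-Z_*$, where $(2,Z_*)$ is an equilibrium and so is not on the orbit.

Suppose that the orbit crosses the transversal $\{X=2,\ Z<Z_*\}$ twice. The arc between two consecutive crossings and the segment joining them form a Jordan curve. This curve encloses the past or the future half of the orbit, contrary to $Z\to\infty$. Hence $X-2$ changes sign exactly once, at a point $\xi_1$. By (ii), $X\asymp\xi^{2-n}/\Gamma$ on $(\xi_0,2]$. Therefore $\xi_1\le C\xi_0$ and $a(\xi_1)\asymp\eps\xi_0^{2-n}\ge\eps$, which proves (iv).

At a zero of $\dot X$ beyond $\xi_1$ we would have $k<X<2$ and
\[
\ddot X=\alpha Z(2-X)(X-k)>0 .
\]
Then $X$ would increase from that point on, contrary to $\liminf X=k$. So $X$ decreases on $[\xi_1,\infty)$, and $k\le X\le X(1)\le C\eps$ for $\xi\ge1$. This gives $\kappa\le C\eps$ and $Z\ge\xi$ for $\xi\ge1$. Finally, $\dot X\le0$ implies $X-k\le C\eps/Z\le C\eps/\xi$. Integration proves (iii).
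\end{proof}

\begin{proof}[Proof of \eqref{asy}]
By \eqref{ode}, $(\rho A)'=-\alpha k\rho\,\xi^{n-1}$. Integrating from $\xi_0$ to $\infty$, we find
\[
\gamma_G=\xi_0^n\Big/\int_{\xi_0}^\infty\rho\,\xi^{n-1}d\xi\ \sim\ |\mathbb S^{n-1}|(4\pi)^{-n/2}\xi_0^n ,
\]
since $\rho\to e^{-\xi^2/4}$ with an integrable majorant. The relation $\eps\Gamma(1)\to1$ gives $\xi_0^2\sim2(n-2)/m$ for $n\ge3$, and $\xi_0^2\sim4/(m\log m)$ for $n=2$.
\end{proof}

\end{document}
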